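\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Alt}{Alt}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Prob}{Prob}
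\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introconj}[introtheorem]{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Odd torsion in Tate--Shafarevich groups]{Odd torsion in Tate--Shafarevich groups of quadratic twists over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a global function field, and let $m$ be odd. We show that $\Sha(A_\chi)$ has a direct summand $(\Z/m\Z)^s$ for a positive proportion of quadratic twists $A_\chi$, provided that $A[m]$ is tame and the size of the constant field is prime to $2m$ and large in terms of $\dim A$, $m$ and $s$. For such fields, this proves a conjecture of Bhargava, Klagsbrun, Lemke Oliver and Shnidman. For elliptic curves with a $p$-isogeny, where the heuristics of Delaunay and Poonen--Rains fail, we find the distribution that replaces them and prove it in the limit of large constant field. The same model gives a conjecture over $\Q$, in answer to a question of Shnidman and Weiss.
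\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a non-zero abelian variety over a global field $K$, with Tate--Shafarevich group
\[\Sha(A)=\ker\Bigl(H^1(K,A)\to\prod_v H^1(K_v,A)\Bigr).\]
As $\chi$ runs over the quadratic characters of $G_K$, the groups $\Sha(A_\chi)$ of the twists of $A$ are expected to behave like random groups. Bhargava, Klagsbrun, Lemke Oliver and Shnidman conjecture that, for every $m>1$, a positive proportion of them contain an element of order $m$ \cite[Conj.~1]{BKLS2}. For elliptic curves, the heuristics of \cite{Del,PR,BKLPR} suggest an exact distribution.

For odd torsion, little of this is known. Over $\Q$, the positive proportion results come from isogenies whose Selmer ratio forces a large Selmer group \cite{BKLS2,SW}. The same mechanism contradicts the heuristics. Shnidman and Weiss \cite{SW} exhibit an elliptic curve with a $5$-isogeny for which at least $22.9\%$ of twists have $\Sha[5]\ne0$, against a predicted $12.4\%$, and they ask for heuristics that hold in all cases. We address both the conjecture and this question over function fields with large constant field.

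Let $K$ be the function field of a smooth projective geometrically connected curve $C/\F_q$, with $q$ odd. Fix a non-empty finite set $S$ of places, containing those of bad reduction, and characters $\psi_v\colon G_{K_v}\to\{\pm1\}$ for $v\in S$. Let $\Sigma_n$ be the set of quadratic characters that restrict to $\psi_v$ at each $v\in S$ and whose conductor away from $S$ has degree $n$. We always take $n$ congruent modulo $2$ to the total degree of the places where $\psi_v$ ramifies, since otherwise $\Sigma_n$ is empty. We call $(\Sigma_n)$ a \emph{family of twists}.

\begin{introtheorem}\label{thm:A}
Let $g,s\ge1$ and let $m>1$ be odd. There is a constant $Q=Q(g,m,s)$ with the following property. Suppose that $q>Q$ is prime to $2m$, and let $A/K$ be an abelian variety of dimension $g$ with $A[m]$ tamely ramified. Then, in every family of twists,
\[\liminf_{n\to\infty}\frac{\#\{\chi\in\Sigma_n:\Sha(A_\chi)\text{ has a direct summand }(\Z/m\Z)^s\}}{\#\Sigma_n}>0.\]
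\end{introtheorem}

Tameness is automatic if $\operatorname{char}K>2g+1$. Nothing else is assumed about the Galois action, the endomorphisms, the polarizations or the reduction of $A$, and we do not assume that $\Sha$ is finite.

Now let $p$ be an odd prime, and let $E/K$ be a non-isotrivial elliptic curve with a $p$-isogeny whose kernel is not isomorphic to its Cartier dual. The last condition is automatic if $q$ is not a square modulo $p$, and its analogue over $\Q$ always holds. The curves $p$-power isogenous to $E$ then form a chain of $p$-isogenies
\[E_0\xrightarrow{\ \phi_1\ }E_1\xrightarrow{\ \phi_2\ }\cdots\xrightarrow{\ \phi_k\ }E_k,\qquad k\ge1.\]
In a family of twists, the Selmer ratio of $\phi_{i,\chi}$ (Definition~\ref{def:ratio}) is a constant $p^{u_i}$. We will see that $u_1\ge\dots\ge u_k$ and that these integers have the same parity.

Our model depends only on $p$ and $u=(u_1,\dots,u_k)$. Take a finite set $\cI$, and give each $a\in\cI$ a \emph{type} $t_a\in\{0,\dots,k\}$ so that
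\begin{equation}\label{eq:types}
\#\{a:t_a\ge i\}-\#\{a:t_a<i\}=u_i\qquad(1\le i\le k).
\end{equation}
There are thus $(u_t-u_{t+1})/2$ indices of type $t$ for $0<t<k$, while the numbers of types $0$ and $k$ grow with $\#\cI$. Let $(x_{ab})$ be a Haar-random alternating $\cI\times\cI$ matrix over $\Z_p$. Let $\delta_i(a,b)$ be the distance from $i$ to the interval with endpoints $t_a,t_b$, and set
\[M_i=\bigl(p^{\delta_i(a,b)}x_{ab}\bigr),\qquad \cS_i=\ker\bigl(M_i\colon(\Q_p/\Z_p)^{\cI}\to(\Q_p/\Z_p)^{\cI}\bigr).\]
For example, if $k=1$, then
\[M_0=\begin{pmatrix}X&Y\\-Y^{\mathsf T}&pZ\end{pmatrix},\qquad M_1=\begin{pmatrix}pX&Y\\-Y^{\mathsf T}&Z\end{pmatrix},\]
where $Y$ has $u_1$ more columns than rows. Let $H=(H_0,\dots,H_k)$ range over tuples of groups, each of the form $(\Q_p/\Z_p)^r\oplus F\oplus F$ with $r\le1$ and $F$ a finite abelian $p$-group.

\begin{introtheorem}\label{thm:B}
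The limits
\[\mu_{p,u}(H)=\lim_{\#\cI\to\infty}\Prob(\cS_i\simeq H_i\text{ for all }i)\]
exist and sum to $1$. For each $H$ and $\epsilon>0$, there is a constant $Q=Q(p,u,H,\epsilon)$ with the following property. Suppose that $q>Q$ is prime to $6p$. Then, for every $E/K$ as above and every family of twists with Selmer ratios $p^{u_1},\dots,p^{u_k}$,
\[\limsup_{n\to\infty}\left|\frac{\#\{\chi\in\Sigma_n:\Sel_{p^\infty}(E_{i,\chi})\simeq H_i\text{ for all }i\}}{\#\Sigma_n}-\mu_{p,u}(H)\right|<\epsilon.\]
\end{introtheorem}

Since the answer does not involve $K$, it suggests the following statement over $\Q$.

\begin{introconj}\label{conj:C}
Let $E/\Q$ be an elliptic curve with an isogeny of odd prime degree $p$. Let $d$ run over the squarefree integers lying in fixed square classes at $\infty$, at $p$ and at the bad primes, ordered by $|d|$. Then $(\Sel_{p^\infty}(E_{i,d}))_i$ has distribution $\mu_{p,u}$, where $p^{u_i}$ is the Selmer ratio of $\phi_{i,d}$.
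\end{introconj}

Together with the model of \cite{BKLPR} for curves with no $p$-isogeny, this covers every elliptic curve over $\Q$ and every odd $p$. For the curve of Shnidman and Weiss, it predicts that $\Sha(E_d)[5]\ne0$ for $31.88\ldots\%$ of squarefree $d$ (Section~\ref{sec:example}).

We prove nothing new over $\Q$. In particular, it remains open whether every prime occurs in the Tate--Shafarevich group of some elliptic curve over $\Q$. Also, since $Q$ depends on $m$, Theorem~\ref{thm:A} covers only finitely many $m$ over any one field.

Both proofs start by sorting Selmer classes according to the smallest Galois submodule from which they arise. The classes belonging to a given submodule are counted by Hurwitz spaces with prescribed local behavior (Section~\ref{sec:covers}). Here the deep input is the homological stability theorem of Landesman and Levy \cite{LL}. The resulting averages involve Gauss sums, which we do not evaluate in general. For Theorem~\ref{thm:A}, an inequality between two such averages is enough to separate $\Sha$ from the Mordell--Weil group (Section~\ref{sec:A}). For Theorem~\ref{thm:B}, we evaluate the Gauss sums and match them with the moments of a random Hermitian matrix over the Eichler order generated by Galois (Section~\ref{sec:B}). The moments of $\#\Sel_p$ grow too fast for the usual uniqueness argument, so we control the tails with $\Sel(\phi_1)$ instead.

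The closest earlier work is that of Ellenberg--Landesman \cite{EL} and Landesman--Levy \cite{LL}, which builds on \cite{EVW}. They confirm the predictions of \cite{BKLPR} over function fields with large constant field. They assume, among other things, that $A[p]$ is geometrically irreducible, that $A$ has a fiber of toric rank one, and that $p$ is prime to the component groups. These hypotheses exclude the phenomena studied here. Our count of components uses the lifting invariant of \cite{Wood} and ideas of Conway and Parker; related counts appear in \cite{Santens,SaW}. Biswas and Creutz \cite{BC} realize any finite abelian group of order prime to $q$ inside $\Sha$ of infinitely many elliptic curves over $K$, with no lower bound on $q$. Koymans and Smith \cite{KS} predict the order of magnitude of Selmer moments in the presence of isogenies. For $2$-torsion in quadratic twist families, which is governed by different methods, see \cite{Smith,KY}.

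\section{Selmer groups in families of quadratic twists}

Fix $A/K$ and a family of twists, and put $U=C\setminus S$. Throughout, $N$ denotes a finite Galois submodule of $A(K^{\mathrm{sep}})$ that is tamely ramified and has order prime to $2q$.

\subsection{Primitive classes and the Selmer ratio}

\begin{definition}\label{def:ratio}
For $v\in S$, let $\cL_v(N)=\ker\bigl(H^1(K_v,N\otimes\psi_v)\to H^1(K_v,A_{\psi_v})\bigr)$. The \emph{Selmer ratio} of the twisted isogeny $A_\chi\to(A/N)_\chi$ is
\[c(N)=\prod_{v\in S}\frac{\#\cL_v(N)}{\#H^0(K_v,N\otimes\psi_v)}.\]
We write $\Sel_\chi(N)$ for the Selmer group of this isogeny.
\end{definition}

As $\#N$ is prime to $q$, the factor at $v$ is the ratio of Tamagawa numbers $c_v((A/N)_{\psi_v})/c_v(A_{\psi_v})$; see \cite[Lem.~3.8]{Sch}.

Let $\chi\in\Sigma_n$ with $n>0$, and let $D\subset U$ be its conductor away from $S$. Inertia at a point of $D$ acts on $N\otimes\chi$ by $-1$, so the local cohomology there vanishes. At the other points of $U$, the Selmer condition is to be unramified. Hence
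\[\Sel_\chi(N)=\{\xi\in H^1(U\setminus D,N\otimes\chi):\xi_v\in\cL_v(N)\text{ for all }v\in S\}.\]
No subquotient of $N\otimes\chi$ has invariants, so $N\mapsto H^1(U\setminus D,N\otimes\chi)$ is left exact. Each class $\xi$ therefore comes from a unique smallest submodule $N_\xi$. If $f\colon N\to N'$ is a homomorphism, then $f(\xi)$ comes from a submodule of $N'$ exactly when $\xi$ comes from its preimage, so
\begin{equation}\label{eq:functorial}
N'_{f(\xi)}=f(N_\xi).
\end{equation}
Call $\xi$ \emph{primitive} if $N_\xi=N$. By uniqueness, this can be tested over $\overline\F_q$. Let $\Prim_\chi(N)$ be the set of primitive elements of $\Sel_\chi(N)$. The local conditions for a submodule are induced from those for $N$, so
\begin{equation}\label{eq:decomp}
\#\Sel_\chi(N)=\sum_{N'\subset N}\#\Prim_\chi(N').
\end{equation}

\subsection{The average number of primitive classes}

Let $\Alt(N)$ be the group of alternating Galois-equivariant pairings $\beta\colon N\times N\to(K^{\mathrm{sep}})^\times$. Each is also a pairing on every quadratic twist of $N$. Define
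\[\gamma_v(\beta)=\frac1{\#\cL_v(N)}\sum_{\eta\in\cL_v(N)}e^{2\pi i\inv_v(\eta\cup_\beta\eta)},\qquad
\fm(N)=c(N)\sum_{\beta\in\Alt(N)}\ \prod_{v\in S}\gamma_v(\beta).\]
Say that $\eta\in\prod_v\cL_v(N)$ is \emph{unobstructed} if $\sum_v\inv_v(\eta_v\cup_\beta\eta_v)=0$ for all $\beta\in\Alt(N)$. By orthogonality of characters,
\begin{equation}\label{eq:mprob}
\fm(N)=c(N)\cdot\#\Alt(N)\cdot\Prob(\eta\text{ is unobstructed})>0.
\end{equation}

\begin{proposition}\label{prop:moments}
If $q$ is large in terms of $\#N$, then the average of $\#\Prim_\chi(N)$ over $\chi\in\Sigma_n$ tends to $\fm(N)$ as $n\to\infty$.
\end{proposition}

The proof occupies the next section.

\section{Dihedral covers of a surface}\label{sec:covers}

Let $X$ be a compact connected oriented surface with non-empty boundary and interior $X^\circ$. Let $N$ be a local system of finite abelian groups of odd order on $X$, and put $G=N\rtimes\{\pm1\}$. We call $r_x=(x,-1)$ the \emph{reflection} with \emph{label} $x$. Fix a $G$-torsor $P_\partial$ on $\partial X$.

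A \emph{cover} consists of a non-empty finite set $D\subset X^\circ$, a $G$-torsor $P$ on $X\setminus D$ whose monodromy around each point of $D$ is a reflection, and an isomorphism $P|_{\partial X}\simeq P_\partial$. It has a sign character $\chi=P/N$, and $P/\{\pm1\}$ is a torsor under $N\otimes\chi$. The cover is \emph{primitive} if this torsor comes from no proper local subsystem of $N$. Let $\cH_n$ be the space of primitive covers with $\#D=n$, a finite covering of the unordered configuration space $\Conf_n(X^\circ)$. We always give $n$ the parity of the number of boundary circles on which $P_\partial/N$ is non-trivial.

The points in a fiber of $P/\{\pm1\}$ correspond to the reflections in the automorphism group of the fiber of $P$. We will use the following fact:
\begin{equation}\label{eq:transitive}
\text{the monodromy of a primitive cover permutes these reflections transitively.}
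\end{equation}
Indeed, the orbit of a local monodromy at $D$ is closed under $(x,y)\mapsto2x-y$. It is therefore a coset of a subgroup of $N$, and it reduces the torsor to that subgroup.

\subsection{Components}

Put $Z=\bigwedge^2N$, and form the central extension $\widetilde G=(Z\times N)\rtimes\{\pm1\}$ of $G$, where
\[(z,x)(z',x')=(z+z'+x\wedge x',\,x+x')\]
and $-1$ sends $(z,x)$ to $(z,-x)$. Each reflection has a unique lift of order $2$. Since $H^2(X,Z)=0$, every cover lifts to a $\widetilde G$-torsor with monodromy of order $2$ around $D$, and the lift is unique up to twisting by $H^1(X,Z)$. Restricting it to the boundary gives the \emph{invariant} of the cover, which lies in
\[\cT=\{\text{lifts of }P_\partial\text{ to }\widetilde G\}/H^1(X,Z).\]
This set is a torsor under $H^2(X,\partial X;Z)$, which is the group of coinvariants $Z_{\pi_1(X)}$.

\begin{lemma}\label{lem:components}
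There is an $n_0$, depending only on $\#N$, such that the invariant gives a bijection $\pi_0(\cH_n)\to\cT$ for $n\ge n_0$.
\end{lemma}

\begin{proof}
Call a tuple of labels $w=(x_1,\dots,x_{2h})$ \emph{closed} if $r_{x_1}\cdots r_{x_{2h}}=1$. The product of the lifts of order $2$ is then an element $z(w)\in Z$. A \emph{pair} is a tuple $(x,x)$. We can insert a closed tuple into any cover, in a small disc away from $D$, and then move this disc around without changing the cover elsewhere. The insertion changes the invariant by the image of $\pm z(w)$.

\emph{Step 1: closed tuples with the same value of $z$ are related by braid moves and by insertions and deletions of pairs.} A closed tuple can be braided past an entry $y$ either unchanged or with each $x_i$ replaced by $2y-x_i$. So the classes of closed tuples form an abelian group under concatenation, with inverse given by reversal, and the class of a tuple is unchanged by translating its entries. Cyclic rotation of a closed tuple is also a braid move.

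Inserting a suitable pair after the third entry splits off a closed quadruple. Hence the group is generated by the classes $[x,y]$ of $(0,x,x+y,y)$. Placing $(x,x+x',x+x'+y,x+y)$ in the middle of this quadruple and deleting two pairs gives $[x,y]+[x',y]=[x+x',y]$. Rotation gives $[x,y]=[y,-x]$. Thus the group is a quotient of $\bigwedge^2N$. Since $z([x,y])=-x\wedge y$, the map $z$ is an isomorphism.

\emph{Step 2: two covers $P,P'$ with the same invariant and the same number of branch points are related by motions of the branch points and by insertions and deletions of pairs. The number of extra branch points needed is bounded in terms of $\#N$.}

Moving a branch point around a loop changes the sign character, with its boundary identification, by the dual class in $H^1(X,\partial X;\Z/2\Z)$. So we may assume that $P$ and $P'$ have the same $D$ and $\chi$. They then differ by an element
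\[\delta\in H^1(X\setminus D,\partial X;N\otimes\chi)\simeq H_1(X\setminus D;N\otimes\chi),\]
where the duality uses that small circles around $D$ are acyclic. The monodromy group of $N\otimes\chi$ contains $-1$, so its homology with coefficients in this module vanishes. Hence $\delta$ is a sum of classes $\gamma\otimes t$, where $t\in N$ and $\gamma$ is a loop with trivial monodromy on $N\otimes\chi$.

Insert the two nested pairs $(0,t,t,0)$ into $P$, and carry the first two points together around $\gamma$. The monodromy around these two points is a translation by $\pm t$. The effect is to cut the torsor along their path and reglue it by this translation. When they return, we have $P\pm\gamma\otimes t$ with a closed quadruple inserted. Do this for each term of $\delta$, each time using Step~1 to replace the inserted tuples by a single one of bounded length.

We arrive at $P'$ with a closed tuple $w$ inserted. As the invariants agree, $z(w)=\sum(g_i-1)z_i$, with $g_i\in\pi_1(X)$, $z_i\in Z$ and at most $\#Z$ terms. By Step~1, we may replace $w$ by closed tuples with values $g_iz_i$ and $-z_i$. Carrying the former around $g_i^{-1}$ changes their values to $z_i$, and then Step~1 removes them all.

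\emph{Step 3.} Suppose that a primitive cover has more than $2\#N$ branch points, and move them into a disc. Three of them have the same label, and braid moves make these adjacent without changing that label. Deleting two of the three leaves a primitive cover. So for large $n$, any two points of $\cH_n$ arise from primitive covers $P,P'$ by inserting many pairs.

By \eqref{eq:transitive}, a pair inserted in a primitive cover can be moved anywhere and given any label. Set aside one pair with each label, so that the cover remains primitive throughout. Use the other pairs as a stock for the insertions and deletions of Step~2. This joins any two points of $\cH_n$ with the same invariant.

Finally, covers with one or two branch points exist, since $H^2(X\setminus D,\partial X;N\otimes\chi)=0$. By inserting boundedly many quadruples and pairs, we make such a cover primitive and give it any invariant.
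\end{proof}

\subsection{Homology}

A \emph{rack} is a set $\fc$ with an operation $\triangleright$ such that $(x,y)\mapsto(y,y\triangleright x)$ defines an action of the braid group on each $\fc^n$. This action gives a covering of $\Conf_n(\C)$, and $\CHur^{\fc}$ is the part where the labels generate $\fc$. The \emph{components} of $\fc$ are the orbits of the operators $x\,\triangleright$. If $\fc_1$ is a component, then $\fc/\fc_1$ is the rack of orbits of the operators $x\,\triangleright$ with $x\in\fc_1$.

\begin{theorem}[{Landesman--Levy \cite[Thm.~1.4.6]{LL}}]\label{thm:LL}
Let $\fc_1$ be a component of a finite rack $\fc$. There are constants $I,J$, depending only on $\#\fc_1$ and on the largest order of an element of $\fc_1$ acting on $\fc$, with the following property. Let $Y$ be a component of $\CHur^{\fc}$ with $n_1$ labels in $\fc_1$, and let $Y'$ be its image in $\CHur^{\fc/\fc_1}$. Then $H_i(Y,\Q)\to H_i(Y',\Q)$ is an isomorphism for $n_1>Ii+J$.
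\end{theorem}

Landesman and Levy also treat punctured surfaces. Our covers are identified with $P_\partial$ on every boundary circle, and we deduce the statement for these directly from Theorem~\ref{thm:LL}.

\begin{lemma}\label{lem:homology}
Suppose that the number of boundary circles of $X$ is even and at least $2\operatorname{genus}(X)+2$. There are constants $I$, depending only on $\#N$, and $J'$, such that every component $W$ of $\cH_n$ satisfies
\[H_i(W,\Q)\xrightarrow{\ \sim\ }H_i(\Conf_n(X^\circ),\Q)\qquad\text{for }n>Ii+J'.\]
\end{lemma}

\begin{proof}
\emph{Step 1: stratification.} A hyperelliptic map makes $X^\circ$ an unbranched double cover $\pi\colon X^\circ\to\C\setminus\Omega$, where $\Omega$ is finite and contains $0$. Let $\cC_j\subset\Conf_n(X^\circ)$ be the locus where $D$ contains exactly $j$ whole fibers of $\pi$. It is a connected submanifold of complex codimension $j$. Let $W_j$ be its preimage in $W$.

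We claim that $W_j$ is connected if $n-2j\ge n_0$. Take two covers in $W_j$ with the same $D$, and remove small discs around the $2j$ points in whole fibers. On each new circle, all torsors with reflection monodromy are isomorphic and have a unique lift of order $2$. So we obtain two covers of the smaller surface with the same invariant. Lemma~\ref{lem:components} joins them by a motion of the other $n-2j$ points, which we can perturb to lie in $\cC_j$.

By the Gysin sequences of the stratification, it now suffices to show that $W_j\to\cC_j$ is an isomorphism on $H_i(-,\Q)$ whenever $n-2j>I(i+\#\Omega)+J+n_0$, for some $I\ge1$ and $J$ depending only on $\#N$.

\emph{Step 2: a rack.} Fix a cover $P$ in $W_j$. The \'etale spaces of $P$ and $N$ form a finite covering of $\C\setminus(\Omega\cup\pi(D))$. Let $e$ be the exponent of its monodromy group. Adjoin the covering $z^{1/e}$, and let $\Gamma$ be the monodromy group of the whole, which still has exponent $e$.

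By \eqref{eq:transitive}, the monodromies at the $n-2j$ simple points lie in a conjugacy class $\fc_1$ of size $2\#N$, consisting of the reflections on one sheet or the other. This class generates a normal subgroup $\Gamma_0\simeq G\times G$. The monodromies at the $j$ double points lie in the set $\fc_2\subset\Gamma_0$ of pairs of reflections, a single $\Gamma_0$-conjugacy class. For $\omega\in\Omega$, let $\tau_\omega$ be a local monodromy and let $\fc_\omega$ be a copy of $\Gamma$. Put
\[\fc=\fc_1\sqcup\fc_2\sqcup\bigsqcup_{\omega\in\Omega}\fc_\omega,\]
omitting $\fc_2$ if $j=0$. Let $\Gamma$ act by conjugation on $\fc_1,\fc_2$ and by translation on $\fc_\omega$. Define $\partial\colon\fc\to\Gamma$ to be the inclusion on $\fc_1,\fc_2$ and $g\mapsto g\tau_\omega g^{-1}$ on $\fc_\omega$. Then $x\triangleright y=\partial(x)\cdot y$ makes $\fc$ a rack. The set $\fc_1$ is a component, and its elements act with order $2$.

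A point of $\CHur^{\fc}$ with one label in each $\fc_\omega$ describes a branched $\Gamma$-covering of $\C$ with a marked point near $\infty$ and a marked point near each of $\#\Omega$ special branch points. The cover $P$ gives such a point. Let $Y$ be its component, with image $Y'$ as in Theorem~\ref{thm:LL}. Let $Y_\Omega$ and $Y'_\Omega$ be the loci where the special points have their original positions.

As the other branch points move, the marked points keep track of the identification with $P_\partial$. So the component of $Y_\Omega$ through $P$ covers $W_j$. In $\fc/\fc_1=\Gamma_0\backslash\fc$, the labels from $\fc_1$ and $\fc_2$ act trivially. Those from $\fc_1$ remember only a sheet, and those from $\fc_2$ remember nothing. So the corresponding component of $Y'_\Omega$ is $\cC_j$. By transfer, it suffices to show that $Y_\Omega\to Y'_\Omega$ is a rational homology isomorphism in the stated range.

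\emph{Step 3: fixing the special points.} Let $\cV$ be the kernel of the trace $f_*\Q\to\Q$ for $f\colon Y\to Y'$. By Theorem~\ref{thm:LL}, $H_i(Y',\cV)=0$ when $n-2j>Ii+J$. Order $\Omega$, starting with $0$, and let $Y'_t$ be the locus where the first $t$ special points are fixed. Then $Y'_t$ is a bundle with fiber $Y'_{t+1}$ over the plane with $t$ punctures. We show that the vanishing passes from $Y'_t$ to $Y'_{t+1}$ with the loss of at most one degree.

If $t=0$, the base is contractible. If $t=1$, the label at the second special point selects an $e$-th root of its position, so $Y'_1$ fibers over the $e$-fold cover of $\C^\times$. This group acts by rescaling configurations, because the $e$-th power of the full twist acts trivially on labels. The action trivializes the bundle, together with $\cV$.

If $t\ge2$, the base has free fundamental group $F_t$. Writing $V_i=H_i(Y'_{t+1},\cV)$, we have exact sequences
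\[0\to H_0(F_t,V_i)\to H_i(Y'_t,\cV)\to H_1(F_t,V_{i-1})\to0.\]
If the middle term vanishes in degrees $i$ and $i+1$, then the Euler characteristic $(1-t)\dim V_i$ of $H_*(F_t,V_i)$ is zero. Hence $V_i=0$.
\end{proof}

\subsection{Counting points}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
Adding a good place $v$ to $S$ splits the family into finitely many families. In each, $\cL_v(N)$ is unramified or zero, so $\fm(N)$ is unchanged. We may therefore assume that $\deg S$ is even and at least $2\operatorname{genus}(C)+2$.

Fix $\eta\in\prod_v\cL_v(N)$. The pair $(\psi_v,\eta_v)$ defines a $G$-torsor $P_v$ over $K_v$. Let $\cH_n(\eta)$ parametrize primitive $G$-torsors on $U\setminus D$, with inertia at $D$ generated by reflections, together with isomorphisms to the $P_v$. These objects have no automorphisms. For given $D$, the choices of $\chi$ form a torsor under $H^1_c(\overline U,\Z/2\Z)$, and the remaining choices form a torsor under $H^1_c(\overline U\setminus D,N\otimes\chi)$. By tameness, these groups are locally constant in $D$. So $\cH_n(\eta)$ is finite \'etale over $\Conf_n(U)$. Counting the isomorphisms with the $P_v$ gives
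\begin{equation}\label{eq:count}
\sum_\eta\#\cH_n(\eta)(\F_q)=2^{\#S-1}\prod_{v\in S}\#H^0(K_v,N\otimes\psi_v)\sum_{\chi\in\Sigma_n}\#\Prim_\chi(N).
\end{equation}

The invariant is defined over $\overline\F_q$ just as before. It is Frobenius-equivariant, with values in a torsor $\cT$ under $\Lambda=H^2_c(\overline U,Z)$. Each of its fibers is the image of an analogous finite \'etale scheme of $\widetilde G$-torsors, and so is open and closed.

Lift $(\overline C,\overline S)$ to the Witt vectors. All our data are tame, so they lift as well \cite[Exp.~XIII]{SGA}. The ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper scheme. Hence the cohomology of its finite \'etale covers, and of their quotients by the symmetric group, is the same in both characteristics; see \cite[Prop.~7.7]{EVW}. We may thus apply Lemmas~\ref{lem:components} and~\ref{lem:homology}. In particular, the geometric components of $\cH_n(\eta)$ correspond to the elements of $\cT$ when $n$ is large.

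We next count those defined over $\F_q$. The obstruction to lifting $P_v$ to $\widetilde G$ is $\pm\eta_v\cup\eta_v\in H^2(K_v,Z)$. Under the Hochschild--Serre isomorphism $H^2(K_v,Z)\simeq H^1(\F_v,H^1(I_v,Z))$, it becomes the class of the torsor of geometric lifts. So the class of $\cT$ is, up to sign, the image of $(\eta_v\cup\eta_v)_v$ under
\[\bigoplus_{v\in S}H^2(K_v,Z)\to H^3_c(U,Z)=H^1(\F_q,\Lambda).\]
By duality \cite[\S II.3]{Milne}, the target is dual to $\Alt(N)$, and the map is the sum of the local invariants. Therefore $\cT$ has a rational point exactly when $\eta$ is unobstructed. It then has $\#H^0(\F_q,\Lambda)=\#H^1(\F_q,\Lambda)=\#\Alt(N)$ of them.

Let $W$ be a geometric component defined over $\F_q$. Its degree over $\Conf_n(U)$ is $O((\#N)^n)$. Cutting $X$ into a disc along $b=b_1(X)$ arcs, and using the Fox--Neuwirth cells in the disc, divides $\Conf_n(X^\circ)$ into at most $2^{n+b}$ open cells. So the sum of the Betti numbers of $W$ is $O((2\#N)^n)$. The trace formula, Poincar\'e duality, Deligne's bounds and Lemma~\ref{lem:homology} give
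\[\#W(\F_q)=\#\Conf_n(U)(\F_q)+O\bigl((2\#N)^nq^{\,n-n/2I}\bigr).\]
The main term is $\gg q^n$, and the error is $o(q^n)$ if $q>(2\#N)^{2I}$.

Taking $N=0$ in \eqref{eq:count} gives $2^{\#S-1}\#\Sigma_n\sim\#\Conf_n(U)(\F_q)$. Dividing \eqref{eq:count} by this, we find that the average of $\#\Prim_\chi(N)$ tends to \eqref{eq:mprob}.
\end{proof}

\section{Direct summands of Tate--Shafarevich groups}\label{sec:A}

Let $A,g,m,s$ be as in Theorem~\ref{thm:A}. Put $r=s+2g^2+1$. For each prime $p\mid m$, consider the tame submodules
\[N=A[m]^r,\qquad N_p=A[pm]\oplus A[m]^{r-1}\]
of $A^r$. We show that $N_p$ has hardly more primitive classes than $N$ on average. If the Selmer classes were mostly divisible, it would have far more.

\begin{lemma}\label{lem:compare}
We have $\fm(N_p)\le p^{g(2g-1)}\fm(N)$.
\end{lemma}

\begin{proof}
We compare the factors in \eqref{eq:mprob}. Both Selmer ratios are $1$, since both modules are kernels of endomorphisms. Let $f\colon N_p\to N$ be multiplication by $p$ on the first summand and the identity on the rest. It maps $\cL_v(N_p)$ onto $\cL_v(N)$, and it sends unobstructed elements to unobstructed elements. So the probability in \eqref{eq:mprob} is no larger for $N_p$ than for $N$.

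A pairing $\beta\in\Alt(N_p)$ descends to $N$ if it kills $\ker f=mN_p$, that is, if $m\beta=0$. In general, $m\beta$ is an alternating pairing on $A[pm]/pA[pm]\simeq\F_p^{2g}$. Hence $\Alt(N)$ has index at most $p^{g(2g-1)}$ in $\Alt(N_p)$.
\end{proof}

Write $\Sel=\Sel_{m^\infty}(A_\chi)$. Since $A_\chi(K)[m]=0$, we have $\Sel_\chi(N)=\Sel[m]^r$, and similarly for $N_p$. The coordinates of a primitive class $\xi=(\xi_1,\dots,\xi_r)$ are independent over $\Z/m\Z$, since a relation would make $\xi$ come from the kernel of a non-zero map $N\to A[m]$.

\begin{lemma}\label{lem:bad}
The number of $\xi\in\Prim_\chi(N)$ with $(m/p)\xi_1\in m\Sel$ is at most $p^{-r}\#\Prim_\chi(N_p)$.
\end{lemma}

\begin{proof}
The parts prime to $p$ contribute equally to both sides, so assume that $m=p^j$. Map $N$ and $N_p$ onto $A[p]^r$ by multiplying each summand by the appropriate power of $p$. The kernels are $pN$ and $pN_p$. By \eqref{eq:functorial} and Nakayama's lemma, a class is primitive exactly when its image in $\Sel[p]^r$ is primitive.

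The two sets being compared have the same image: the primitive tuples whose first entry is divisible by $p^j$ and whose other entries are divisible by $p^{j-1}$. The fibers have sizes
\[\#\Sel[p^{j-1}]^r\qquad\text{and}\qquad\#\Sel[p^j]\cdot\#\Sel[p^{j-1}]^{r-1}.\]
Their ratio is $\#(p^{j-1}\Sel[p^j])$, which is at least $p^r$ if the image is non-empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $\xi\in\Prim_\chi(N)$, let $F_\xi\simeq(\Z/m\Z)^s$ be the span of $\xi_1,\dots,\xi_s$. Call $\xi$ \emph{good} if $F_\xi\cap m\Sel=0$. The kernel of $\Sel\to\Sha(A_\chi)[m^\infty]$ is divisible, so in this case $F_\xi$ injects into $\Sha(A_\chi)/m\Sha(A_\chi)$. As $F_\xi$ is an injective $\Z/m\Z$-module, the injection splits. Thus $F_\xi$ maps isomorphically onto a direct summand of $\Sha(A_\chi)$.

If $\xi$ is not good, then $m\Sel$ contains an element of $F_\xi$ of some prime order $p$. There are fewer than $p^s$ elements of order $p$, and $\GL_s(\Z/m\Z)$ permutes them transitively. By Lemma~\ref{lem:bad}, the number $Y(\chi)$ of good classes satisfies
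\[Y(\chi)\ge\#\Prim_\chi(N)-\sum_{p\mid m}p^{s-r}\#\Prim_\chi(N_p).\]
Choose $Q$ so that Proposition~\ref{prop:moments} applies to all modules of order at most $m^{4gr}$. By Lemma~\ref{lem:compare}, the lower limit of the average of $Y$ is at least
\[\fm(N)\Bigl(1-\sum_{p\mid m}p^{-g-1}\Bigr)\ge\frac{\fm(N)}2>0.\]
Moreover, $Y(\chi)^2\le\#\Sel_\chi(N\oplus N)$, which has bounded average by \eqref{eq:decomp} and Proposition~\ref{prop:moments}. By Cauchy--Schwarz, $Y(\chi)>0$ for a positive proportion of $\chi$.
\end{proof}

\section{Elliptic curves with a $p$-isogeny}\label{sec:B}

Let $E$ be as in Theorem~\ref{thm:B}. Its $p$-power torsion is tame, since $\operatorname{char}K\ge5$.

\subsection{The order generated by Galois}

Let $V=V_pE$, and let $R\subset\End V$ be the $\Z_p$-algebra generated by $G_K$. The two characters in $E[p]$ are distinct, so $R$ contains an element with distinct eigenvalues in $\F_p$, and hence an idempotent of rank one. As $E$ is not isotrivial, $V$ is irreducible. So, in a suitable basis $e,f$,
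\[R=\begin{pmatrix}\Z_p&\Z_p\\p^k\Z_p&\Z_p\end{pmatrix}\]
for some $k\ge1$. The stable lattices are the multiples of $T_i=p^{-i}\Z_pe\oplus\Z_pf$ for $0\le i\le k$. This gives the chain $E_0\to\dots\to E_k$, with $\ker\phi_i=T_i/T_{i-1}$.

Let $\langle\,,\rangle$ be the alternating form with $\langle e,f\rangle=1$, and let $h\mapsto h^*$ be its adjoint involution, which preserves $R$. The $R^\times$-orbits of lines in $V$ are represented by $\Q_pw_t$ for $0\le t\le k$, where
\[w_0=f,\qquad w_t=e+p^tf\quad(0<t<k),\qquad w_k=e.\]
We call $t$ the \emph{type} of the line.

Let $L\subset L'$ be $R$-lattices in $V^r$. Then $N=L'/L$ is the kernel of an isogeny between abelian varieties isogenous to $E^r$. For a line $\lambda\subset V$, put
\[N_\lambda=(L'\cap\lambda^r)/(L\cap\lambda^r)\subset N.\]
If $N'\subset N$ is a submodule, then $N'_\lambda=N'\cap N_\lambda$. The determinant of $V$ is the cyclotomic character, so $\Alt(N)$ is the group of alternating pairings $\beta\colon N\times N\to\Q_p/\Z_p$ with $\beta(hx,y)=\beta(x,h^*y)$ for all $h\in R$. Define
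\[\rho(\beta,\lambda)=\frac{\#\{x\in N_\lambda:\beta(x,N_\lambda)=0\}}{\#N_\lambda}.\]
Since $\beta(hx,hy)=\det(h)\beta(x,y)$, this depends only on the type of $\lambda$. It equals $1$ for types $0$ and $k$, where $N_\lambda$ is the image of an idempotent of determinant $0$.

For $a\in\cI$, write $\lambda_a=\Q_pw_{t_a}$ and $N_a=N_{\lambda_a}$. Set
\[\fm_u(N)=\prod_{a\in\cI}\frac{(\#N_a)^2}{\#N}\cdot\sum_{\beta\in\Alt(N)}\ \prod_{a\in\cI}\rho(\beta,\lambda_a).\]
Adding one index of type $0$ and one of type $k$ does not change this number, so it is independent of $\#\cI$. We show that it is both the arithmetic average and the average in the model.

\subsection{Local factors}

\begin{lemma}\label{lem:local}
Each $u_t-u_{t+1}$ is even and non-negative, and $\fm(N)=\fm_u(N)$.
\end{lemma}

\begin{proof}
Let $v\in S$, and let $B\to B'$ be the isogeny over $K_v$ given by $L\subset L'$ and twisted by $\psi_v$.

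Suppose first that $E_{\psi_v}$ has split multiplicative reduction, and let $\lambda=\lambda_v\subset V$ be the line coming from the Tate torus. Then $B\to B'$ lifts to an isogeny of the uniformizing split tori, with kernel $N_\lambda$. Hence $\cL_v(N)$ is the image of
\[H^1(K_v,N_\lambda)=K_v^\times\otimes N_\lambda(-1).\]
Write an element of this group as $\eta=\varpi\otimes y+\zeta\otimes y'$, where $\varpi$ is a uniformizer and $\zeta$ generates the $p$-power roots of unity in $K_v$. On $N_\lambda(-1)$, the pairing $\beta$ takes values in $H^0(K_v,\Q_p/\Z_p(-1))$, and
\[\eta\cup_\beta\eta=2\beta(y,y')\cdot(\varpi\cup\zeta).\]
The symbol $\varpi\cup\zeta$ generates the dual group $H^2(K_v,\Z_p(2))$. Averaging over $y'$ and then $y$ gives $\gamma_v(\beta)=\rho(\beta,\lambda_v)$. The factor at $v$ of the Selmer ratio of $\phi_i$ is $p$ if $\ker\phi_i$ lies in the torus, which means that $\lambda_v$ has type at least $i$. Otherwise it is $p^{-1}$.

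Suppose next that the Tamagawa numbers at $v$ of all the twisted $E_i$ are prime to $p$. An $R$-lattice in $V^r$ has the form $e\otimes L_e\oplus f\otimes L_f$, for lattices $L_f\subset L_e\subset p^{-k}L_f$ in $\Q_p^r$. By elementary divisors, it is $\GL_r(\Q_p)$-equivalent to a direct sum of lattices $T_i$. The $p$-part of a Tamagawa number depends only on the Tate module, so $c_v(B')$ is prime to $p$. Thus $\cL_v(N)$ comes from the identity component of the N\'eron model of $B'$, and consists of unramified classes. It follows that $\gamma_v(\beta)=1$. The local Selmer ratios are also $1$.

The only remaining case is that $p=3$ and the reduction has type $\mathrm{IV}$ or $\mathrm{IV}^*$. Inertia then generates $\Z_3[\zeta_3]\subset R$, which stabilizes only two lattices up to scaling, so $k=1$. In this case $R\simeq T_0\oplus T_1$, so $L'$ is projective and $\beta$ lifts to an equivariant pairing $L'\times L'\to\Q_p(1)$. Every $\eta\in\cL_v(N)$ comes from the finite group $H^1(K_v,L'\otimes\psi_v)$. So $\eta\cup_\beta\eta$ lifts to a torsion element of $H^2(K_v,\Q_p(1))=\Q_p$, and again $\gamma_v(\beta)=1$.

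It follows that, for $0<t<k$, exactly $(u_t-u_{t+1})/2$ of the lines $\lambda_v$ have type $t$. This proves the first claim, and shows that $\prod_v\gamma_v(\beta)=\prod_a\rho(\beta,\lambda_a)$.

It remains to show that $c(N)=\prod_a(\#N_a)^2/\#N$. Each side has the form $\Phi(L')/\Phi(L)$, for a function $\Phi$ on $R$-lattices that is $\GL_r(\Q_p)$-invariant and multiplicative in direct sums. On the left, $\Phi$ is the $p$-part of the product of the Tamagawa numbers. On the right, it is
\[\prod_a\frac{[L\cap\lambda_a^r:T_0^r\cap\lambda_a^r]^2}{[L:T_0^r]},\]
with generalized indices. So it suffices to take $N=T_i/T_{i-1}$. Then $N_a=N$ if $t_a\ge i$, and $N_a=0$ otherwise. Both sides equal $p^{u_i}$ by \eqref{eq:types}.
\end{proof}

\subsection{Moments of the model}

Order $\cI$. For $a<b$, choose independent Haar-random $h_{ab}\in R$, and put $h_{ba}=h_{ab}^*$ and $h_{aa}=0$. For $N=L'/L$ as above, define
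\[\cS(N)=\Bigl\{(\xi_a)\in\bigoplus_aN_a:\ \sum_bh_{ab}\xi_b\in N_a\text{ for all }a\Bigr\}.\]
This construction commutes with direct sums, and $\cS(N')=\cS(N)\cap(N')^{\cI}$ for $N'\subset N$. Call $\xi$ \emph{primitive} if its coordinates generate $N$ over $R$. Then the analogue of \eqref{eq:decomp} holds.

This recovers the model of the introduction. Indeed, $Rw_t=\Z_pe\oplus p^t\Z_pf$, so
\[\langle w_{t_a},h_{ab}w_{t_b}\rangle=p^{\min(t_a,t_b)}x_{ab},\]
where $(x_{ab})$ is a Haar-random alternating matrix. The lattice $T_i\cap\lambda_a$ is generated by $p^{-\min(i,t_a)}w_{t_a}$, and the form $p^i\langle\,,\rangle$ is unimodular on $T_i$. Since
\[i+\min(t_a,t_b)-\min(i,t_a)-\min(i,t_b)=\delta_i(a,b),\]
we obtain $\cS(p^{-j}T_i/T_i)\simeq\cS_i[p^j]$. Similarly, $\cS(T_i/T_{i-1})$ is the kernel of the block $B_i$ of $(x_{ab}\bmod p)$ with rows $t_a<i$ and columns $t_b\ge i$.

\begin{lemma}\label{lem:model}
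The expected number of primitive elements of $\cS(N)$ tends to $\fm_u(N)$ as $\#\cI\to\infty$.
\end{lemma}

\begin{proof}
Fix a primitive $\xi\in\bigoplus N_a$. By orthogonality of characters,
\[\Prob(\xi\in\cS(N))=\frac{\nu(\xi)}{\prod_a\#(N/N_a)},\]
where $\nu(\xi)$ is the number of tuples of homomorphisms $y_a\colon N/N_a\to\Q_p/\Z_p$ with
\begin{equation}\label{eq:dual}
y_a(h\xi_b)+y_b(h^*\xi_a)=0\qquad\text{for all }a\ne b\text{ and }h\in R.
\end{equation}
A bounded number of the $\xi_b$ generate $N$, and the corresponding $y_b$ determine the rest. So $\nu(\xi)$ is bounded independently of $\cI$.

The coordinates of types $0$ and $k$ range over two subgroups whose sum is $N$. So for a proportion of $\xi$ tending to $1$, there are disjoint sets $\cI_1,\cI_2,\cI_3\subset\cI$ whose coordinates each generate $N$. Given such a $\xi$ and a solution of \eqref{eq:dual}, define
\[\beta(x,x')=\sum_{a\in\cI_1}y_a(h_a^*x')\qquad\text{for }x=\sum_{a\in\cI_1}h_a\xi_a.\]
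For $b\notin\cI_1$, equation \eqref{eq:dual} gives $\beta(x,h\xi_b)=-y_b(h^*x)$. This shows that $\beta$ is well defined, and it satisfies $\beta(hx,x')=\beta(x,h^*x')$. The equations between $\cI_2$ and $\cI_3$ show that $\beta$ is antisymmetric. Hence $\beta\in\Alt(N)$, and $y_a=\beta(\xi_a,\cdot\,)$ for every $a$. Conversely, this formula solves \eqref{eq:dual} for each $\beta\in\Alt(N)$. Therefore
\[\nu(\xi)=\#\{\beta\in\Alt(N):\beta(\xi_a,N_a)=0\text{ for all }a\}.\]
The average of the right side over all $\xi$ is $\sum_\beta\prod_a\rho(\beta,\lambda_a)$. There are $\prod_a\#N_a$ vectors $\xi$, so the lemma follows.
\end{proof}

\subsection{From moments to the distribution}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $j\ge1$, and consider the random variables
\[\sigma=\#\Sel(\phi_{1,\chi}),\qquad Y_i=\bigl(\#\Sel_{p^l}(E_{i,\chi})\bigr)_{1\le l\le j},\qquad Y=(\sigma,Y_0,\dots,Y_k).\]
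Use the same letters for their counterparts in the model. Every monomial in the entries of $Y$ is the size of the Selmer group of a product of isogenies. By \eqref{eq:decomp}, Proposition~\ref{prop:moments} and Lemmas~\ref{lem:local} and~\ref{lem:model}, it has the same limiting average in both settings, once $q$ is large in terms of the monomial. We need two further facts. Below, $\kappa$ denotes various constants depending only on $p,u,j$ and the value $y$ chosen later.

First, every entry of $Y$ is at most $\kappa\sigma^\kappa$. Indeed, $\widehat\phi_i$ maps $\ker\phi_{i+1}$ isomorphically to $\ker\phi_i$, and so injects $\Sel(\phi_{i+1,\chi})$ into $\Sel(\phi_{i,\chi})$. The Greenberg--Wiles formula \cite[Thm.~8.7.9]{NSW} gives $\#\Sel(\widehat\phi_{i,\chi})=p^{-u_i}\#\Sel(\phi_{i,\chi})$. Factoring $[p]$, we get
\[\#\Sel_p(E_{i,\chi})\le p^{-u_k}\sigma^2,\]
and $\#\Sel_{p^l}\le(\#\Sel_p)^l$. The same bounds hold in the model. There $\ker B_{i+1}\subset\ker B_i$, and both $M_{i-1}$ and $M_i$ are block triangular modulo $p$, after reordering columns, with diagonal blocks $B_i$ and $-B_i^{\mathsf T}$.

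Second, the moments of $\sigma$ are small. As $\ker\phi_1$ is not self-dual, every submodule $N$ of $(\ker\phi_1)^r$ has $\Alt(N)=0$. So the limiting average of $\sigma^r$ is
\begin{equation}\label{eq:small}
\sum_{l=0}^r\binom rl_{\!p}\,p^{u_1l}\le\kappa^rp^{r^2/4}.
\end{equation}

Now fix a possible value $y$ of $Y$, with first entry $p^b$. By the first fact, $Y$ takes finitely many values with $\sigma\le p^b$. Choose a polynomial $F$ that agrees with the indicator function $1_{Y=y}$ on these. For $r>b$, put
\[F_r(Y)=F(Y)\prod_{l=b+1}^r\frac{\sigma-p^l}{p^b-p^l}.\]
Then $F_r(Y)=1_{Y=y}$ whenever $\sigma\le p^r$. By the first fact again, there is an integer $d$ independent of $r$ such that
\[|F_r(Y)-1_{Y=y}|\le\kappa\,p^{-r^2/2}\sigma^{r+d}\]
always holds. By \eqref{eq:small}, the limiting average $\epsilon_r$ of the right side tends to $0$ as $r\to\infty$. For $q$ large in terms of $r$, every limit point of $\Prob(Y=y)$, in either setting, lies within $\epsilon_r$ of the common limiting average of $F_r$. Hence the probabilities in the model converge, and the arithmetic limit points lie within $2\epsilon_r$ of their limit.

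The finite parts of $\Sel_{p^\infty}(E_{i,\chi})$ and $\cS_i$ have every cyclic factor an even number of times. This follows from the Cassels--Tate pairing and from the normal form of alternating matrices, respectively. Since $H_i$ has corank at most $1$, being isomorphic to $H_i$ can therefore be detected on $p^j$-torsion, for $j$ large in terms of $H$. So the event in the theorem has the form $Y=y$.

It remains to show that the $\mu_{p,u}(H)$ sum to $1$. The average of $\#\cS_i[p]$ is bounded, so the corank of $M_i\bmod p$ is bounded outside an event of arbitrarily small probability. Given its reduction modulo $p^k$, the matrix $M_i$ is uniform among alternating lifts. Splitting off a unimodular block leaves a matrix of bounded size that is uniform in one of finitely many classes modulo $p^k$. Such a matrix has corank at most $1$ almost surely. Thus, uniformly in $\cI$, all but an arbitrarily small part of the mass lies on finitely many tuples $H$.
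\end{proof}

\section{An example: the elliptic curves of conductor $11$}\label{sec:example}

We finish by making the model explicit and applying Conjecture~\ref{conj:C} to the curve of \cite{SW}. Write $\pi_j=\prod_{l=1}^j(1-p^{-l})$.

\begin{proposition}\label{prop:explicit}
Under $\mu_{p,u}$, we have the following.
\begin{enumerate}
\item The dimension of $H_0[p]$ is distributed as $u_1+j+\operatorname{corank}X_j$. Here $j\ge\max(0,-u_1)$ has probability $p^{-j(j+u_1)}\pi_\infty/(\pi_j\pi_{j+u_1})$, and $X_j$ is a uniform alternating $j\times j$ matrix over $\F_p$.
\item Given $H_i[p^k]$, the group $H_i$ has the conditional distribution predicted in \cite{BKLPR}.
\end{enumerate}
\end{proposition}

\begin{proof}
Modulo $p$, we have $M_0=\left(\begin{smallmatrix}X&B_1\\-B_1^{\mathsf T}&0\end{smallmatrix}\right)$, with $X$ and $B_1$ independent and uniform. Its kernel is an extension of the radical of $X|_{\ker B_1^{\mathsf T}}$ by $\ker B_1$. If $j=\dim\ker B_1^{\mathsf T}$, then $\dim\ker B_1=j+u_1$. The usual count of matrices of given rank gives (1). Part (2) holds because $M_i$ is uniform among the alternating lifts of its reduction modulo $p^k$.
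\end{proof}

In particular, $\Sel(\phi_1)$ follows a Cohen--Lenstra distribution with average size $1+p^{u_1}$. Over $\Q$, this average is a theorem when $p=3$ \cite{BKLS1}.

Conjecture~\ref{conj:C} is well posed. Complex conjugation supplies the idempotent that makes the isogeny class a chain. For $0<t<k$, the module $E_t[p]$ is the sum of $\ker\phi_{t+1}$ and $\ker\widehat\phi_t$. At each place, its Kummer image is maximal isotropic, and so contains the sum of the two isogeny conditions with even codimension. The sum of these codimensions is $u_t-u_{t+1}$.

Now take $p=5$ and
\[E_0\colon y^2+y=x^3-x^2-7820x-263580,\qquad E_1=X_0(11),\qquad E_2=X_1(11).\]
By \cite[\S6]{SW}, only $\infty$ and $11$ contribute to the Selmer ratio of $\phi_{1,d}$. The exponent $u_1$ counts how many of the two conditions $d>0$ and $d\in\Q_{11}^{\times2}$ hold. Hence $u_1=2,1,0$ for proportions $\frac{11}{48},\frac12,\frac{13}{48}$ of squarefree integers.

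Assume Conjecture~\ref{conj:C} and the finiteness of $\Sha$. Then, for almost all $d$, we have $\Sha(E_{0,d})[5]=0$ exactly when $\dim\Sel_5(E_{0,d})\le1$. If $u_1=2$, this never happens, which is the bound $11/48$ of \cite{SW}. If $u_1\in\{0,1\}$, it happens exactly when $j=0$ in Proposition~\ref{prop:explicit}. The predicted proportion of $d$ with $\Sha(E_{0,d})[5]\ne0$ is therefore
\[1-\Bigl(\frac{13}{48}+\frac12\cdot\frac54\Bigr)\pi_\infty=1-\frac{43}{48}\prod_{l\ge1}(1-5^{-l})=0.31886\ldots.\]

\end{document}
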